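# The giant component of a random singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the global shape of the singular loci of a random Kostlan map $\psi_d\colon S^m\to\mathbb R^k$. Suppose that the locus has dimension at least two and that its singularity class carries a nonzero mod 2 obstruction. We prove that, with overwhelming probability, it has exactly one large component. This component is almost $d^{-1/2}$-dense, and each of its intermediate Betti numbers is at least of order $d^{m/2}$. For the Bargmann–Fock field, the corresponding locus has exactly one unbounded component. The results apply to complete intersections of any codimension, to determinantal varieties and to critical sets of maps.

## 1. Introduction

### 1.1. Overview

Let $\psi_d\colon S^m\to\mathbb R^k$ be the Kostlan map of degree $d$: its components are independent centered Gaussian fields with covariance $\langle x,y\rangle^d$. Its limit at scale $d^{-1/2}$ is the Bargmann–Fock field $f\colon\mathbb R^m\to\mathbb R^k$, whose independent components have covariance $e^{-|x-y|^2/2}$.

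Let $J=J^r_0(\mathbb R^m,\mathbb R^k)$. A *singularity class* is a closed semialgebraic set $W\subset J$ invariant under changes of coordinates in the source. We write $Z(\psi)$ for the set of points where the $r$-jet of $\psi$ belongs to $W$.

The generalized square root law of Lerario and Stecconi [St, Chapter 4] states that the expected total Betti number of $Z(\psi_d)$ has order $d^{m/2}$. Its lower bound, like those of [GW, NS], is obtained inside small balls. It does not say how the local pieces fit together.

For random hypersurfaces of dimension at least two, Sarnak predicted a single giant component carrying a positive part of the topology; see the discussion in [Wi]. For the scalar Bargmann–Fock field with $m\ge3$, Duminil-Copin, Rivera, Rodriguez and Vanneuville [DRRV] proved that $\{f=0\}$ has an unbounded component, and Severo [Se] proved that it is unique. On $S^2$, Muirhead and Wigman [MW] studied giant components of supercritical excursion sets.

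These works use excursion sets $\{f\ge a\}$, which come with a level parameter, positive association and planar duality. A locus of codimension at least two has no such structure. To our knowledge, even the existence of an unbounded component of $\{f_1=f_2=0\}\subset\mathbb R^4$ was not known. We show that a topological obstruction can replace these tools.

### 1.2. Main results

**Definition 1.** A singularity class $W$ of codimension $\kappa\ge1$ is *essential* if the following conditions hold.

(a) It has a connected, open, dense subset $W^\circ$ that is a smooth semialgebraic submanifold of $J$, and $W\setminus W^\circ$ has codimension at least $\kappa+2$ in $J$.

(b) There are a finite group $\Gamma\subset O(k)$ preserving $W$, a closed $\kappa$-manifold $\tilde N$ with a free $\Gamma$-action, and a smooth equivariant map $\tilde N\to J$ that meets $W$ only in $W^\circ$, transversally, along an odd number of orbits.

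Condition (b) says that a mod 2 Thom polynomial of $W$ does not vanish.

**Theorem 2 (Giant component).** *Let $W$ be essential, with $m-\kappa\ge2$. There is $c>0$ such that, with probability $1-O(d^{-\infty})$, the set $Z(\psi_d)$ has a component $\mathcal G_d$ with the following properties.*

1. *Every ball of radius $d^{-1/2}\log^2d$ in $S^m$ meets $\mathcal G_d$.*
2. *Every other component has diameter at most $d^{-1/2}\log^2d$.*
3. *$b_i(\mathcal G_d;\mathbb Z/2)\ge c\,d^{m/2}$ for all $0<i<m-\kappa$.*

Here $O(d^{-\infty})$ means $O(d^{-a})$ for every $a$.

**Theorem 3 (Percolation).** *Under the same hypotheses, $Z(f)$ has almost surely exactly one unbounded component. The probability that the unit cube meets a bounded component of diameter at least $R$ is $O(R^{-\infty})$.*

**Corollary 4.** *Theorems 2 and 3 apply to:*

1. *the complete intersections $\{\psi_d=0\}$, for all $1\le k\le m-2$;*
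2. *the loci where the differential of $\psi_d$ has rank at most $\rho<\min(m,k)$, if $(m-\rho)(k-\rho)\le m-2$; this includes the critical set of $\psi_d$ for all $3\le k\le m$;*
3. *the loci where an $a\times b$ matrix of independent Kostlan polynomials has rank at most $\rho<\min(a,b)$, if $(a-\rho)(b-\rho)\le m-2$.*

**Remark.** The dimension hypothesis cannot be dropped, since planar nodal lines are bounded [Al]. Condition (b) cannot be dropped either, since high level sets do not percolate [MS]. We do not treat curves in ambient dimension $m\ge3$.

### 1.3. A comment on the proof

The obstruction forces long components to occur with polynomially small probability. Since $m-\kappa\ge2$, this remains true after sparse random holes are punched in space. A surgery then shows that refilling the holes helps connectivity at least as much as adding a few solid blocks would. These blocks provide a monotone parameter, along which a polynomial lower bound improves to supercritical behavior.

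We adapt several known ideas:

- holonomic approximation combined with a homological argument, from [St];
- stability estimates from [NS], Cameron–Martin shifts from [Se], and detours around defects from [AP];
- the comparison of two parameters of Aizenman and Grimmett [AG];
- the use of the OSSS inequality in [DRT];
- reflection for two-point bounds [Ce], merging by sprinkling [BT, DGRS], and exploration by shells [CCN].

### 1.4. Structure of the paper

Section 2 collects preliminaries. The surgery is constructed in Section 3, and its cost is estimated in Section 4. Section 5 produces long connections and Section 6 proves local uniqueness. The theorems follow in Section 7, and Corollary 4 is checked in the Appendix.

## 2. Preliminaries

Fix $W$ as in Theorem 2, with a semialgebraic Whitney stratification compatible with $W^\circ$. Homology has coefficients in $\mathbb Z/2$. Constants $c,C>0$ depend only on $W$ unless otherwise indicated.

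A *cell* is a cube $y+[0,1]^m$ with $y\in\mathbb Z^m$, and a *face* is a face of a cell, of any dimension $0,\dots,m$. We set $\square_R=[-R,R]^m$ and view $j^r_x\varphi$ as an element of $J$ by translation.

### 2.1. Stability

For a subspace $L\subset\mathbb R^m$, let $\Delta_L$ be the set of jets $j_0^{r+1}\varphi$ such that $j^r\varphi|_L\colon L\to J$ fails to be transverse to the strata of $W$ at $0$. This set is semialgebraic, and it is closed by Whitney's condition (a).

**Lemma 5.** *The codimension of $\Delta_L$ is at least $\dim L+1$.*

*Proof.* Transversality to a stratum $S$ fails when some nonzero conormal covector $\lambda$ satisfies $\lambda(j^r_0\partial_v\varphi)=0$ for all $v\in L$. Let $i\le r$ be the exact order of $\lambda$, so that $\lambda$ is a covector on the space $J^i$ of $i$-jets.

Consider the conic semialgebraic subset of $T^*J^i$ formed by the pairs $(j^i_0\varphi,\lambda)$ with $\lambda$ conormal to $S$ at $j^r_0\varphi$. The Liouville form vanishes on it at generic points. It is therefore isotropic, and its projectivization has dimension at most $\dim J^i-1$.

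If $\sigma\neq0$ is the principal symbol of $\lambda$, the equation indexed by $v\ne0$ has principal symbol $v\cdot\sigma\ne0$. Thus the equations impose $\dim L$ independent conditions on the derivatives of order $i+1$. ∎

Let $L(x)$ be the direction of the open face containing $x$. Define the *margin*
$$\tau_\varphi(x)=\min\{1,\operatorname{dist}(j^{r+1}_x\varphi,\Delta_{L(x)})\}.$$
It is lower semicontinuous in $x$, and 1-Lipschitz in the jet. By Thom's transversality theorem, it is everywhere positive for generic $\varphi$.

**Lemma 6.** *Let $\varphi$ be a smooth centered Gaussian field on a cell. Suppose that the densities of its $(r+1)$-jets and $\mathbb E\|\varphi\|_{C^{r+2}}$ are bounded by $K$. Then $\mathbb P(\min\tau_\varphi<\delta)\le C(K)\delta^{1/2}$.*

*Proof.* By Gaussian concentration, we may restrict to the event $\|\varphi\|_{C^{r+2}}\le\log(1/\delta)$. On a face of dimension $p$ and direction $L$, take a $\delta$-net with $O(\delta^{-p})$ points. A margin below $\delta$ forces the jet at a net point to lie within $C\delta\log(1/\delta)$ of $\Delta_L$. By Lemma 5 and the volume bound for tubes around semialgebraic sets [YC], this has probability at most $C\delta^{p+1}\log^C(1/\delta)$ at each point. ∎

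**Lemma 7.** *Let $X$ be a finite union of closed faces, and let $\varphi,h$ be smooth with $|j^{r+1}h|<\tau_\varphi$ on $X$. There is an isotopy of $X$, preserving every face, which carries $Z(\varphi)\cap X$ onto $Z(\varphi+th)\cap X$ at time $t\in[0,1]$.*

*Proof.* Each map $j^r(\varphi+th)$ is transverse to $W$ on every face. The faces, intersected with the preimages of the strata and of $J\setminus W$, give a Whitney stratification of $X\times[0,1]$ whose strata submerse onto $[0,1]$. Apply Thom's first isotopy lemma [GM]. ∎

### 2.2. A parity argument

By (a), a generic map from a $(\kappa+1)$-manifold to $J$ misses $W\setminus W^\circ$. Hence mod 2 intersection numbers with $W$ are defined and homotopy invariant. The same holds for sections of bundles with fiber $(J,W)$.

**Lemma 8.** *Let $s_t$, $t\in[0,1]$, be a continuous family of such sections over a compact $\kappa$-manifold, avoiding $W$ on the boundary. If the intersection number is odd, then $\{(x,t):s_t(x)\in W\}$ contains a compact connected set meeting both $t=0$ and $t=1$.*

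*Proof.* For a generic smooth approximation, this set is a compact 1-manifold with an odd number of endpoints at $t=0$. One of its arcs therefore reaches $t=1$. Take a Hausdorff limit of these arcs. ∎

### 2.3. Blocks, holes and wires

Write $f=q*\xi$, where $\xi$ is an $\mathbb R^k$-valued white noise and $q(x)=(2/\pi)^{m/4}e^{-|x|^2}$. All jets of $f$ are nondegenerate. For a large even integer $\ell$, set
$$q_\ell(x)=q(x)\chi(|x|/\ell),\qquad g=q_\ell*\xi,$$
where $\chi$ is a smooth cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. By Lemma 6, the margins of $f$ and $g$ are almost surely positive. In particular, $Z(f)$ and $Z(g)$ are locally path connected.

The *block* at the *site* $z\in\mathbb Z^m$ is $Q_z=\ell z+\square_{\ell/2}$. For $S\subset\mathbb Z^m$, let $\Lambda(S,n)$ be the union of the blocks whose sites are within sup-distance $n$ of $S$. Given two families of blocks, called *holes* and *wires*, put
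$$\mathcal O=\big(Z(g)\setminus\text{holes}\big)\cup\text{wires}.$$
We write "$A_1\leftrightarrow A_2$ in $V$" if a path in $\mathcal O\cap V$ joins $A_1$ to $A_2$. The points so joined to $A$ form the *cluster* of $A$ in $V$. The set $\mathcal O\cap Q_z$ is determined by the data in $\Lambda(z,1)$.

## 3. Surgery by holonomic approximation

Let $\square$ be a cube made of cells. We say that $\Phi$ *saturates* $\square$ if one component of $Z(\Phi)\cap\square$, called the *core*, contains $Z(\Phi)\cap\partial\square$ and meets the interior of every cell of $\square$. This property is preserved by the isotopies of Lemma 7.

We use the relative Holonomic Approximation Theorem [EM, §3.1]. Let $A\subset\mathbb R^m$ be a compact polyhedron of positive codimension. Let $F$ be a $J$-valued map near $A$, equal to $j^r\varphi$ near a subpolyhedron $A_0$. Then there are a diffeomorphism $\Theta$, arbitrarily $C^0$-close to the identity, and a smooth $\tilde\varphi$ near $\Theta(A)$ with $j^r\tilde\varphi$ arbitrarily close to $F$. Moreover, $\Theta=\mathrm{id}$ and $\tilde\varphi=\varphi$ near $A_0$.

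**Lemma 9.** *Let $\tau_\varphi>0$ on $\square$, and let $B\in\mathbb N$. There is a smooth $\Phi$ that saturates $\square$, has positive margin there, and differs from $\varphi$ only on a compact subset of $\operatorname{int}\square$. Its core can be taken to have $b_i\ge B$ for all $0<i<m-\kappa$.*

*Proof.* Call *meridian* the boundary of a small $\kappa$-disk transverse to $W^\circ$. Since $W^\circ$ is connected, any two meridians are homotopic in $J\setminus W$, up to a reflection of the disk.

*Step 1: creating components.* In a small ball disjoint from $Z(\varphi)$, embed $E=\mathbb T^{m-\kappa}\times\mathbb D^\kappa$. Define $F$ on $\partial E$ by projecting to $\partial\mathbb D^\kappa$ and applying a meridian. Apply holonomic approximation along $\partial E$, glue the result to $\varphi$ with a cutoff, and perturb generically inside the ball.

The new locus misses $\Theta(\partial E)$. Its part inside $\Theta(E)$ is a compact mod 2 cycle by (a), and has odd intersection with the disk fibers. Hence one component $Y$ projects onto the torus with odd degree. By Poincaré duality on the torus, $H^*(\mathbb T^{m-\kappa})\to H^*(Y)$ is injective.

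Create at least $B$ such components, including one in each cell. Continue to call the resulting map $\varphi$.

*Step 2: joining components.* Let $Z=Z(\varphi)\cap\square$, and let $Z^\circ$ be its part in $\operatorname{int}\square$ lying over $W^\circ$. By transversality, $Z^\circ$ is a dense submanifold of dimension $m-\kappa$, and $Z$ has finitely many components.

To join two of them, choose points $x_0,x_1\in Z^\circ$ on them and small transverse $\kappa$-disks $D_0,D_1$ at these points. Parametrize the disks so that the meridians $j^r\varphi|_{\partial D_0}$ and $j^r\varphi|_{\partial D_1}$ are homotopic. Since $\kappa<m-1$, the space of $\kappa$-frames in $\mathbb R^{m-1}$ is connected. The disks are therefore the ends of a thin embedded tube $\mathbb D^\kappa\times[0,1]\subset\operatorname{int}\square$.

In general position, the lateral boundary of the tube meets $Z$ in finitely many points of $Z^\circ$. Choose disjoint small disks in $Z^\circ$ around these points, and call them the *cuts*.

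On the boundary of the tube, let $F=j^r\varphi$ near $D_0\cup D_1$, and let $F$ be the homotopy of meridians on the lateral part. Apply holonomic approximation relative to $D_0\cup D_1$. Cut off near the lateral part and perturb generically there, keeping the map fixed near $D_0\cup D_1$. We can arrange that the support of the modification meets $Z$ only inside the cuts.

The jet of the new map $\Phi$ avoids $W$ on the lateral boundary of the deformed tube. By Lemma 8, $Z(\Phi)$ joins $x_0$ to $x_1$ in that tube. Removing the open cuts disconnects no component of $Z$, because $m-\kappa\ge2$.

Since $m\ge3$, we can do this simultaneously along disjoint tubes joining all components of $Z$. Then $\Phi$ saturates $\square$.

*Step 3: Betti numbers.* Let $\mathcal K$ be the core. For each $Y$ from Step 1, let $Y'$ be $Y$ without its open cuts. Inclusion and excision give maps
$$\bigoplus_Y H_i(Y')\longrightarrow H_i(\mathcal K)\longrightarrow\bigoplus_Y H_i(Y,\text{cuts}).$$
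For $0<i<m-\kappa$, the map $H_i(Y')\to H_i(Y)$ is onto and $H_i(Y)\to H_i(Y,\text{cuts})$ is injective. The composition therefore has rank $\sum_Y b_i(Y)\ge B$. ∎

**Corollary 10.** *There is a smooth $\mathbb Z^m$-periodic map $\Psi$, with margin bounded below, such that $Z(\Psi)$ contains a path along every chain of facet-adjacent cells.*

*Proof.* Work on $\mathbb R^m/\mathbb Z^m$. Perform Step 1 with thin tori straddling the facets, so that the locus meets every facet. Then saturate the cell. The cores of adjacent cells intersect. ∎

Next we realize the surgery by shifts of the noise. Set $\|h\|_*=\sup_x e^{|x|^2/4}|j_x^{r+1}h|$.

**Lemma 11.** *(i) Every $h\in C_c^{r+1}$ is a $\|\cdot\|_*$-limit of functions $q*v$ with $v\in C_c$.*

*(ii) Given $K,D,\delta$, there are $\eta>0$ and a finite set $\mathcal V\subset C_c(\mathbb R^m,\mathbb R^k)$ with the following property for large $\ell$. If $\varphi$ is smooth and $\|\varphi\|_{C^{r+2}(\square_{D+1})}\le K$, then for some $v\in\mathcal V$ the map $\varphi+q_\ell*v$ saturates $\square_D$ with margin at least $\eta$, and*
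$$|j_x^{r+1}(q_\ell*v)|\le\delta e^{-|x|^2/4}\qquad\text{for }x\notin\operatorname{int}\square_D .$$

*Proof.* (i) A continuous functional on the $\|\cdot\|_*$-closure of $C_c^\infty$ is a distribution $\mu=\sum\partial^\beta(e^{|x|^2/4}\nu_\beta)$, where the $\nu_\beta$ are finite measures. If $\mu$ annihilates all $q*v$, it annihilates all translates of $q$. Then the entire Laplace transform of $e^{-|x|^2}\mu$ vanishes, so $\mu=0$. Conclude by Hahn–Banach.

(ii) The admissible maps have compact closure in $C^{r+1}(\square_{D+1})$. Given $\varphi_0$ in this closure, choose a nearby smooth map of positive margin, and let $\Phi$ be its saturation from Lemma 9. Multiply $\Phi-\varphi_0$ by a fixed cutoff equal to $1$ near $\square_D$. The product is as small as we wish outside $\operatorname{int}\square_D$. Approximate it by some $q*v$, using (i).

We have $\|q_\ell*v-q*v\|_*\to0$ as $\ell\to\infty$. By Lemma 7, this $v$ works for all $\varphi$ near $\varphi_0$ and all large $\ell$. Take a finite subcover. ∎

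## 4. The cost of a connection

This section shows that the field can imitate one wire at a cost exponential in $\ell$. It is important that $C_0$ below does not depend on $a$.

**Proposition 12.** *There are $M,C_0$ such that the following holds for every $a>0$ and all $\ell\ge\ell_0(a)$. Fix holes and wires, with no hole in $\Lambda(z,M)$, and a finite union of blocks $V\supset\Lambda(z,M)$. Let each of $A_1,A_2\subset V$ be a block or a compact set disjoint from $\Lambda(z,M)$.*

*Let $\mathcal E=\{A_1\leftrightarrow A_2\text{ in }V\}$, and let $\mathcal E^z$ be the same event with an additional wire at $z$. If $\mathcal F$ is determined by the noise outside $\Lambda(z,M-2)$, then*
$$\mathbb P(\mathcal F\cap\mathcal E^z)\le e^{C_0\ell}\,\mathbb P(\mathcal F\cap\mathcal E)+e^{-a\ell}.$$
*The sets $A_1,A_2$ may also depend on that outside noise.*

### 4.1. Good curves

Write $g=\sum_yg_y$, where $g_y$ is generated by the noise in the cell $y$. Put
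$$\|h\|_y=\sup_xe^{|x-y|^2/2}|j_x^{r+2}h|,\qquad X_y=\|g_y\|_y .$$
The $X_y$ are independent. By Sobolev embedding and Gaussian concentration, they have Gaussian tails uniformly in $\ell$. Call $x$ *$K$-good* if, for all $y$ and $x'$,
$$X_y\le K+|x-y|,\qquad \tau_g(x')\ge\exp\big(-(K+|x-x'|)^{3/2}\big).$$

**Lemma 13.** *For every $a$ there is $K$ such that, for large $\ell$, the following has probability at least $1-e^{-a\ell}$. Any two connected subsets of $\Lambda(0,1)$ of diameter at least $\ell/2$ are joined by a curve of $K$-good points of length at most $4\sqrt m\,\ell$.*

*Proof.* For $z\in\mathbb Z^m$ and an integer $t\ge K_0$, put $g^{z,t}=\sum_{|y-z|\le t}g_y$. Call the closed ball $B(z,t)$ a *defect* if $X_z>t$, or if the margin of $g^{z,t}$ is below $2e^{-t^{3/2}}$ somewhere on the cell $z$. For large $K_0$ and $\ell$, Lemma 6 bounds the probability of this by $e^{-ct^{3/2}}$. Disjoint balls are defects independently.

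A point $x$ outside all defects is $(K_0+\sqrt m+1)$-good. Indeed, for any $z$ take $t=\lceil K_0+|x-z|\rceil$. Then $X_z\le t$. These bounds give $|j^{r+1}(g-g^{z,t})|\le e^{-t^2/4}$ on the cell $z$, and hence $\tau_g\ge e^{-t^{3/2}}$ there.

Fix a large $C_1=C_1(m)$. With probability at least $1-e^{-a\ell}$, there is no sequence of disjoint defects $B(z_i,t_i)$ meeting $\Lambda(0,10m)$ such that
$$\sum t_i\ge\ell/1000,\qquad\sum|z_{i+1}-z_i|\le C_1\sum t_i. \tag{4.1}$$
Indeed, there are at most $e^{Cs}$ candidate sequences with $\sum t_i=s$, each has probability at most $e^{-c\sqrt{K_0}\,s}$, and $K_0$ can be taken large. We work on this event.

Almost surely, finitely many defects meet $\Lambda(0,10m)$. By Vitali's lemma, choose a disjoint subfamily whose triples cover them. Call *islands* the components of the union of the quadrupled balls. An island of diameter $b$ contains a chain of balls with $\sum t_i\ge b/8$ and $\sum|z_{i+1}-z_i|\le8\sum t_i$.

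Each of the two given sets contains a point outside the convex hulls of all islands. Otherwise there would be a sequence of distinct islands, with consecutive hulls intersecting and with total diameter at least $\ell/2$. Concatenating their chains would give (4.1). Let $x,x'$ be two such points.

Take a 2-plane through $x$ and $x'$; it cuts the quadrupled balls in disks. Consider the union of $[x,x']$ and the boundary circles of these disks, and let $\mathcal T$ be its component containing the segment. Let $s$ be the sum of the $t_i$ over the circles in $\mathcal T$. The length of $\mathcal T$ is at most $|x-x'|+8\pi s$. A walk covering $\mathcal T$ twice orders these balls with $\sum|z_{i+1}-z_i|\le C(\ell+s)$. Since (4.1) is excluded, $s<\ell/1000$.

Now follow the segment from $x$. On meeting a component of the union of disks, follow its outer boundary to its last intersection with the segment. Neither endpoint is enclosed, so this gives a curve in $\mathcal T$ from $x$ to $x'$ outside the open disks. After erasing loops, it has the required length and avoids all defects. ∎

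### 4.2. Proof of Proposition 12

Take $z=0$ and $M=20m$. If $A_1$ or $A_2$ is a block, declare it a wire; this changes neither event. Work on $\mathcal F\cap\mathcal E^z\setminus\mathcal E$ and on the event of Lemma 13, applied with $a+1$.

There are paths $P_1,P_2$ in $\mathcal O\cap V$ from $A_1,A_2$ to $Q_0$. Extending them inside the blocks $A_i$ if necessary, we may assume that they have diameter at least $\ell$. Lemma 13 gives a good curve $\gamma$ from $P_1$ to $P_2$.

We will choose constants $D_0\ll D_1\ll D$, where $D_0$ does not depend on $K$. Assume first that no point of $\gamma$ is within sup-distance $10D$ of both paths. Replace $\gamma$ by the subarc from its last point $x_1$ at sup-distance $D$ from $P_1$ to its next point $x_2$ at sup-distance $D$ from $P_2$. Let $H$ be a chain of at most $C\ell$ facet-adjacent cells following $\gamma$.

*Step 1: a path along $H$.* Choose a trigonometric polynomial $u$ such that $\|q*u-\Psi\|_{C^{r+1}}<\frac1{10}\inf\tau_\Psi$. Resample the noise in the cells within distance $D_1$ of $H$, obtaining $g'=\sum g'_y$. On the resampled cells, require
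$$\|g'_y-q_\ell*(u1_y)\|_y\le\delta_0\ \text{ if }\operatorname{dist}(y,H)\le D_0,\qquad \|g'_y\|_y\le\operatorname{dist}(y,H)\ \text{ otherwise},$$
where $1_y$ is the indicator of the cell $y$.

The first condition has probability at least $c(\delta_0)$ for large $\ell$, since $g'_y$ converges in law as $\ell\to\infty$ and $q*(u1_y)$ lies in the Cameron–Martin space of the limit. The second has probability at least $1-e^{-cj^2}$ at distance $j$, and there are at most $C\ell j^m$ cells at that distance. All conditions therefore hold with probability at least $e^{-C(\delta_0,D_0)\ell}$, whatever the value of $D_1$.

On $H$ we then have
$$|j^{r+1}(g'-q_\ell*u)|\le C\delta_0+Ce^{-D_0^2/4}+C(K)e^{-D_1^2/4}.$$
Fix $\delta_0$ and $D_0$ independently of $K$, and then $D_1=D_1(K)$, so that the right side is below $\frac1{10}\inf\tau_\Psi$. By Lemma 7 and Corollary 10, $Z(g')$ contains a path along $H$, and $\tau_{g'}\ge c$ on $H$.

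*Step 2: the old paths survive.* Let $X$ be the union of the cells meeting $P_1\cup P_2$. For $x\in X$, put $b=\operatorname{dist}(x,\gamma)\ge D-1$. Goodness gives
$$|j_x^{r+1}(g'-g)|\le C(K)e^{-b^2/4},\qquad\tau_g(x)\ge e^{-(K+b)^{3/2}}.$$
Choose $D=D(K)$ so that the first bound is less than half of the second.

The isotopy of Lemma 7 preserves holes, wires and $V$. It moves the $P_i$ to paths for $g'$ that visit the same cells. If $A_i$ is not a block, the field is unchanged near it, and we prepend the track of the starting point under the isotopy.

*Step 3: joining the three paths.* Let $\square^1,\square^2$ be lattice translates of $\square_{2D}$ centered near $x_1,x_2$. They are disjoint, and each is entered by its own path $P_i$ and missed by the other. The $C^{r+2}$-norm of $g'$ near them is at most $C(K)$.

Apply Lemma 11(ii) to $\square^1$, and then to $\square^2$. Take $\delta$ so small that, outside the interior of its own cube, each shift is below one quarter of $\tau_{g'}$ on $X\cup H$. For the second shift, also take $\delta$ below the margin $\eta$ of the first saturation. By Lemma 7, the final field saturates both cubes and retains the parts of the three paths outside their interiors.

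Where a path enters the interior of one of the cubes, it is either on the singular locus or in a wire containing a cell of that cube. In both cases it is joined to the core. Hence $\mathcal E$ holds for the final field.

If some point of the original curve is within sup-distance $10D$ of both paths, take $H$ empty and saturate a single translate of $\square_{11D}$ around that point.

*Step 4: counting.* For large $\ell$, all changes to the noise occur in $\Lambda(0,M-2)$, so $\mathcal F$ and the $A_i$ are unaffected. The final noise has the form $\xi^H+v$. Here $(H,v)$ belongs to a deterministic list of size at most $C(K)e^{C\ell}$, and $\|v\|_{L^2}\le C(K)$. For fixed $H$, the resampled noise $\xi^H$ is a white noise.

Apply the Cameron–Martin formula, splitting according to whether the density exceeds $e^\ell$:
$$\mathbb P(\xi^H+v\in\mathcal F\cap\mathcal E)\le e^\ell\,\mathbb P(\mathcal F\cap\mathcal E)+e^{-c(K)\ell^2}.$$
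Sum over the list and divide by the probability in Step 1. Since $C(K)\le e^\ell$ for large $\ell$, the resulting $C_0$ does not depend on $a$. ∎

## 5. Long connections

From now on $w$ is a large integer, $\varepsilon=w^{-\alpha}$, and $\ell$ is an even integer nearest to $\frac{\alpha}{2C_0}\log w$. Thus
$$e^{C_0\ell}\le C\varepsilon^{-1/2},$$
and the error in Proposition 12 is $O(w^{-\infty})$. Exponents in expressions $\varepsilon^C$ will depend only on $m$. We fix $\alpha>0$ so small that all these expressions exceed $w^{-1/10}$. Distances in this section are measured in blocks.

**Proposition 14.** *Fix $B$, and let $w$ be large. Let $\Pi\subset\mathbb Z^m$ be a path from $x$ to $y$ made of at most $4m$ axis-parallel segments, each of length at most $w^B$. With no holes and no wires,*
$$\mathbb P\big(Q_x\leftrightarrow Q_y\text{ in }\Lambda(\Pi,2w)\big)\ge1/w .$$

To prove it, make each block independently a hole with probability $t$ and a wire with probability $p$. Let $\omega_z$ consist of the noise and the two marks of $Q_z$. The model is invariant under the symmetries of $\mathbb Z^m$. Until §5.4 we take $t=t_0=10^{-m}$ and write $\mathbb P_p$.

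### 5.1. The topological obstruction

Let $T=\lceil\log^2w\rceil$, and consider the slab of blocks with $|z_m|\le T$. Its *central column* consists of the blocks with $z_1=\dots=z_{m-1}=0$. Let $\theta_n(p)$ be the probability that this column is joined, within the slab, to horizontal sup-distance $n+\frac12$. Set $\theta_0=1$.

**Lemma 15.** *For $n=w^2$, we have $\theta_{n-1}(0)\ge cn^{-m}$.*

*Proof.* Let $N=\tilde N/\Gamma$, as in Definition 1. Triangulate $N$ and choose a piecewise linear map $\pi\colon N\to\mathbb R^\kappa$ that is injective on each simplex. Its fibers are finite, so the components of preimages of small boxes are uniformly small. Dilating $\pi$ by $Cn$, we arrange that the covering $\tilde N\to N$ is trivial over each component of the preimage of any open box of radius $5n$. Let $\tilde\pi\colon\tilde N\to\mathbb R^\kappa$ be the composite map.

For a site $z$, let $z'$ denote its first $\kappa$ coordinates. The group $\Gamma$ acts freely on the components $U$ of $\tilde\pi^{-1}(z'+(-5n,5n)^\kappa)$. Attach to each pair $(z,U)$ a white noise $\xi_{z,U}$ on $Q_z$. Require $\xi_{z,\gamma U}=\gamma\xi_{z,U}$ for $\gamma\in\Gamma$, and take the noises otherwise independent.

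For $u\in\tilde N$ and $y\in\mathbb R^{m-\kappa}$, let $s(u,y)$ be the $r$-jet at $(\tilde\pi(u),y)$ of the field generated by the $\xi_{z,U}$ with $U\ni u$. The map $s$ is continuous and equivariant. It is therefore a section of the bundle with fiber $(J,W)$ over $N\times\mathbb R^{m-\kappa}$.

Call *charts* the components of $\pi^{-1}(v+(-2n,2n)^\kappa)$, for $v\in n\mathbb Z^\kappa$. There are at most $C$ charts. Over a lift of one chart, a single noise is used for each block. Hence $s$ is there the pullback of the jet of one field with the law of $g$.

By a path count, with probability at least $1/2$ no chain of holes joins $x_m=-T$ to $x_m=T$ within horizontal distance $Cn$. On that event, there is a continuous function $\phi$ on this region that does not vanish on the holes and has sign $\pm$ on $x_m=\pm T$. Consider the sections
$$(u,x_m)\longmapsto\big(s(u,y),\ \phi(\pi(u),y)\big),\qquad y=(x_{\kappa+1},0,\dots,0,x_m),$$
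over $N\times[-T,T]$, with parameter $x_{\kappa+1}\in[0,n]$. This uses $m\ge\kappa+2$. By linear homotopy and (b), their intersection number with $W\times\{0\}$ is odd.

Lemma 8, applied to $W\times\{0\}$, gives a compact connected set along which $x_{\kappa+1}$ runs from $0$ to $n$. Choose a point of it with $x_{\kappa+1}=0$. Take the component of this point in the part where $\pi$ stays within sup-distance $n$ of its initial value. This component either is the whole set or reaches distance $n$, and it lies over one chart.

Its image in $\mathbb R^m$ is a connected subset of a copy of $Z(g)$. It avoids the holes, lies in the slab, and has horizontal extent at least $n$. A union bound over charts and columns finishes the proof. ∎

### 5.2. Adding wires

We use the OSSS inequality [OSSS]; see [DRT] for general product spaces. If a randomized algorithm determines an event $E$ by querying independent variables, then
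$$\operatorname{Var}1_E\le\sum_z\delta_z\operatorname{Inf}_z .$$
Here $\delta_z$ is the probability that variable $z$ is queried, and $\operatorname{Inf}_z$ is the probability that resampling it changes $1_E$.

**Lemma 16.** *For large $w$, we have $\theta_{10w}(2\varepsilon)\ge\varepsilon^{3^m+2}$.*

*Proof.* Let $n=w^2-1$ and $p\in[\varepsilon,2\varepsilon]$. Choose $j\in\{1,\dots,n\}$ uniformly. Explore the cluster of the surface at horizontal distance $j+\frac12$, within the part of the slab that defines $\theta_n$. This determines the event, and
$$\delta_z\le\frac Cn\sum_{j\le n}\theta_j(p)\le C\big(w^{-1}+\theta_{10w}(2\varepsilon)\big).$$

Suppose that resampling $\omega_z$ changes the outcome. Then wiring all of $\Lambda(z,1)$ makes the failing configuration succeed. Adding these wires one at a time gives
$$\operatorname{Inf}_z\le2\varepsilon^{-3^m}\sum_{|y-z|_\infty\le1}\mathbb P_p(\text{the wire at }y\text{ is pivotal}).$$

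We may assume $\theta_n(2\varepsilon)\le1/2$. The OSSS inequality and Russo's formula then yield
$$(\log\theta_n)'(p)\ge\frac{c\,\varepsilon^{3^m}}{w^{-1}+\theta_{10w}(2\varepsilon)} .$$
By Lemma 15, the integral of the left side over $[\varepsilon,2\varepsilon]$ is at most $C\log w$. The claim follows. ∎

### 5.3. Joining long clusters

We will use the following exploration several times. Let $S$ be the set of sites whose blocks lie in $V$ and meet a given set $A$ or its cluster in $V$. The event $\{S=S_0\}$, and the cluster on that event, are determined by the variables within distance $1$ of $S_0$.

Replace all other variables by those of an independent copy $\omega'$. The resulting *mixed configuration* has the original law and the same cluster. Outside $\Lambda(S,2)$, its set $\mathcal O$ agrees with $\mathcal O(\omega')$.

**Lemma 17.** *Suppose that a path in $\mathcal O(\omega')$ joins a block of $S_1$ to a block of $S_2$, and that every site of $S$ within distance $3$ of the path belongs to $S_1\cup S_2$. Then one can add at most six wires to the mixed configuration, within distance $3$ of the path, so that a wired block of $S_1$ is joined to a wired block of $S_2$.*

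*Proof.* Take a minimal subpath from $\Lambda(S_1,2)$ to $\Lambda(S_2,2)$. Its interior lies outside $\Lambda(S,2)$, so it is present in the mixed configuration. Add at most three wires at each end. ∎

Take $A=Q_x$, $S_1=S$ and $S_2=\{z\}$, and add independent wires with probability $\varepsilon$. This gives
$$\mathbb P_{p+\varepsilon}(Q_x\leftrightarrow Q_z\text{ in }V^+)\ge\varepsilon^6\,\mathbb P_p(Q_x\leftrightarrow Q_y\text{ in }V)\,\mathbb P_p(Q_y\leftrightarrow Q_z\text{ in }V),\tag{5.1}$$
where $V^+$ is $V$ with three more layers of blocks.

Set $s=\lceil\varepsilon^{-3^m-4}\rceil$. We claim that
$$\mathbb P_{C\varepsilon}\big(Q_x\leftrightarrow Q_y\text{ in }\Lambda(x,10s)\big)\ge\varepsilon^C\qquad\text{if }|x-y|_\infty\le3s.\tag{5.2}$$
Let $j\le3s$. By Lemma 16, symmetry and a union bound, there is a site $z$ with $z_1=|z|_\infty=j$ such that $Q_0\leftrightarrow Q_z$ in $\Lambda(0,j)$ has probability at least $\varepsilon^C$. Reflection in $x_1=j$, together with (5.1), joins $0$ to $2je_1$. Repeat in each coordinate, and correct the parities with one wire. This proves (5.2).

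**Lemma 18.** *For an axis-parallel segment $[x,y]$ of length at most $w^B$,*
$$\mathbb P_{C\varepsilon}\big(Q_x\leftrightarrow Q_y\text{ in }\Lambda([x,y],w)\big)\ge\varepsilon^C .$$

*Proof.* By (5.2), we may assume $|x-y|>3s$. Use the wire density in (5.2). Put
$$V_j=\Lambda\big([x,y],\,w-j\lfloor w^{3/4}\rfloor\big),\qquad 0\le j\le T,$$
and explore the cluster of $\partial V_0$ in $V_0$.

Apply Lemma 16 to slabs orthogonal to the segment. Each $\Lambda(u,s)\subset V_0$ contains columns of at least $s/(4T)$ independent slabs. Hence, with probability $1-O(w^{-\infty})$, the cluster meets every such box. By using two independent slabs, suitably translated, we also see that it meets both $Q_x$ and $Q_y$ with probability at least $\varepsilon^C$. Condition on an exploration with all these properties.

For each block of $V_0$ met by the cluster, select a path component of the cluster that meets it. Initially, each selected component is its own *class*. We merge classes in rounds $j=0,\dots,T-1$. Round $j$ uses $\omega'$ and additional wires of density $\varepsilon$ only in $V_j\setminus V_{j+1}$, so this randomness is independent of earlier rounds.

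Suppose that at least two classes meet $V_{j+1}$, and fix one of them. Choose $\lfloor\sqrt w\rfloor$ intermediate box surfaces, at distance more than $100s$ from each other and from $\partial V_j\cup\partial V_{j+1}$. Each surface is connected and meets both the fixed class and another class. Each of its points is within distance $s+1$ of some class. So near each surface there are two blocks at distance at most $3s$, one meeting the fixed class and one meeting another class.

Apply (5.2) and Lemma 17, where $S_1$ consists of the sites meeting the fixed class and $S_2$ of those meeting the others. At each surface, independently, the fixed class is joined to another class meeting $V_j$ with probability at least $\varepsilon^C$. The probability that all attempts fail is at most $\exp(-\varepsilon^C\lfloor\sqrt w\rfloor)$.

There are polynomially many classes. Thus, with probability $1-O(w^{-\infty})$, the following holds in every round: afterwards, the number of classes meeting $V_{j+1}$ is either one or at most half the number that met $V_j$ before. Since $2^T$ exceeds the initial number of classes, only one class meets $V_T$ at the end. It joins $Q_x$ to $Q_y$. ∎

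### 5.4. Proof of Proposition 14

Let $P(t,p)$ be the probability of the event in the proposition, with wires allowed only in $\Lambda(\Pi,3w/2)$. Lemma 18 and (5.1) give $P(t_0,p_1)\ge\varepsilon^C$ for some $p_1\le C\varepsilon$.

Take $t\in[t_0/2,t_0]$ and $p\le p_1$, and let $z$ be a site where wires are allowed. Let $\mathcal F$ be the event that the connection fails when $z$ is not a wire and all blocks of $\Lambda(z,M)$ are holes. If the wire at $z$ is pivotal, then $\mathcal F$ holds. Moreover, the connection then exists when $z$ is a wire and $\Lambda(z,M)$ has no holes.

Condition on the remaining marks and apply Proposition 12. Up to the factor $e^{C_0\ell}$ and an error $O(w^{-\infty})$, we may remove the wire from this last requirement. In the resulting event, the connection exists with no holes in $\Lambda(z,M)$ and fails with all of them. Adding the holes one at a time bounds its probability by
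$$C\sum_{|y-z|_\infty\le M}\mathbb P(\text{the hole at }y\text{ is pivotal}).$$

Summing over $z$ and using Russo's formula, we obtain
$$\partial_pP\le C\varepsilon^{-1/2}(-\partial_tP)+O(w^{-\infty}).$$
Since $p_1\varepsilon^{-1/2}\to0$, the function $P$ increases by at most $O(w^{-\infty})$ along the segment from $(t_0/2,0)$ to $(t_0,p_1)$. Therefore
$$P(0,0)\ge P(t_0/2,0)\ge\varepsilon^C-O(w^{-\infty})\ge1/w.\qquad∎$$

## 6. Local uniqueness

For an integer $R$, say that $\varphi$ satisfies $\mathcal L_R$ if:

- a path in $Z(\varphi)$ joins $\square_R$ to $\partial\square_{1000m^2R}$;
- at most one component of $Z(\varphi)\cap\square_{100mR}$ meets both $\square_{10mR}$ and $\partial\square_{100mR}$.

**Proposition 19.** *The field $f$ satisfies $\mathcal L_R$ with probability $1-O(R^{-\infty})$.*

*Proof.* Choose $w$ so that $n=w^{60m}$ satisfies $10mR\le n\ell\le20mR$. There are now no random holes or wires.

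*Step 1: reductions.* With probability $1-O(w^{-\infty})$, throughout $\square_{1000m^2R}$ we have
$$\tau_f\ge e^{-\ell^{3/2}},\qquad |j^{r+1}(f-g)|\le e^{-c\ell^2}.$$
By Lemma 7, it is enough to treat $g$.

With the same probability, on each cell the entire function $f$ is $C^{r+1}$-approximated within $e^{-c\ell^2}$ by its Taylor polynomial of degree $\ell^2$. Lemma 7 and the Milnor–Thom bound then give at most $\ell^C$ components of $Z(g)$ in each cell. Thus $Z(g)\cap\Lambda(0,n)$ has at most $n^{m+1}$ components.

The first part of $\mathcal L_R$ follows from Proposition 14, applied to $w^2$ parallel segments at mutual distance at least $10w$.

For the second part, enumerate the components of $Z(g)\cap\Lambda(0,n)$ measurably. Let $A_1,A_2$ be the components with two fixed indices, empty if there are too few. Put $V_i=\Lambda(0,2n+i\sqrt n)$ for $0\le i\le\sqrt n$. Let $U_i$ be the event that $A_1$ and $A_2$ are both joined to $\partial V_i$, but not to each other, in $V_i$. These events decrease with $i$. We will prove
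$$\mathbb P(U_i)\le n^{1/4}\big(\mathbb P(U_{i-1})-\mathbb P(U_{i+1})\big)+O(w^{-\infty}).\tag{6.1}$$
Iteration gives $\mathbb P(U_{\sqrt n})=O(w^{-\infty})$, and a union bound over the two indices completes the proof.

To prove (6.1), we join the two clusters near $\partial V_i$. We must control how many different surgeries can lead to the same configuration.

*Step 2: a counting bound.* Let $\partial_i$ be the set of sites of the outer layer of $V_i$. For $\sigma\in\{1,2\}$, $u\in\partial_i$ and $b\le Cw$, consider the cluster of $A_\sigma$ in $V_i\setminus\operatorname{int}\Lambda(u,b)$. Let $H_\sigma(u,b,\nu)$ be the event that it meets $\Lambda(u,b)$ and meets at most $\nu$ of the boxes $\Lambda(u',b)$, $u'\in\partial_i$. In every configuration,
$$\#\{u\in\partial_i:H_\sigma(u,b,\nu)\text{ holds}\}\le\nu.\tag{6.2}$$
To see this, list the boxes being counted as follows. Repeatedly follow a path from $A_\sigma$ until it first meets an unlisted box, and list that box. None of these paths enters the interior of the last box. After that interior is deleted, the cluster still meets all the listed boxes. This proves (6.2).

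*Step 3: choosing a scale.* Let $\mathcal C_\sigma$ be the cluster of $A_\sigma$ in $V_i$, and set
$$N_\sigma(b)=\{u\in\partial_i:\Lambda(u,b)\cap\mathcal C_\sigma\ne\emptyset\}.$$
On $U_i$, these sets have between $1$ and $Cn^m$ elements. Hence for some $\rho=100^jw$ with $0\le j\le17m$,
$$|N_1(100\rho)|\,|N_2(100\rho)|\le n^{1/8}|N_1(\rho)|\,|N_2(\rho)|.$$
Choose powers of two $\nu_\sigma$ with $\nu_\sigma/2<|N_\sigma(100\rho)|\le\nu_\sigma$. Split $U_i$ into $O(\log^2n)$ events $U$, according to $(\rho,\nu_1,\nu_2)$ and the following alternative.

*Near case.* At least half of $N_1(\rho)$ lies in $N_2(20\rho)$, or the same holds with the indices exchanged. Assume the former. A *location* is a site $u\in\partial_i$, and it is *usable* if it lies in $N_1(\rho)\cap N_2(20\rho)$. Its *zone* is $\Lambda(u,30\rho)$. Set $\nu=\nu_1$ and $H(u)=H_1(u,30\rho,\nu_1)$.

*Far case.* Otherwise, a location is a pair $u=(u_1,u_2)$ of sites of $\partial_i$. It is usable if
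$$u_1\in N_1(\rho)\setminus N_2(20\rho),\qquad u_2\in N_2(\rho)\setminus N_1(20\rho).$$
Its zone is $\Lambda(u_1,10\rho)\cup\Lambda(u_2,10\rho)$, and $\nu=\nu_1\nu_2$. Delete the interiors of these two boxes from $V_i$. Let $H(u)$ be the event that, for each $\sigma$, the remaining cluster of $A_\sigma$ meets its own box, misses the other, and meets at most $\nu_\sigma$ of the boxes $\Lambda(u',10\rho)$. This implies both events $H_\sigma(u_\sigma,10\rho,\nu_\sigma)$.

In both cases:

- $H(u)$ depends only on the field outside the interior of the zone;
- at most $\nu$ of the events $H(u)$ hold in any configuration, by (6.2);
- on $U$, at least $\nu/(16n^{1/8})$ locations are usable, and each of them satisfies $H(u)$.

*Step 4: joining the clusters.* Explore $\mathcal C_1\cup\mathcal C_2$ as in §5.3, including the sites of $\Lambda(0,n)$ in $S$. For each usable location, choose a path $\Pi$ as in Proposition 14 from a block meeting $\mathcal C_1$ to a block meeting $\mathcal C_2$.

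In the near case, keep $\Pi$ inside $\Lambda(u,20\rho)$. In the far case, start in $\Lambda(u_1,\rho)$ and go straight out to the box surface at distance $5w$ from $V_i$. Travel along that surface, then return straight to $\Lambda(u_2,\rho)$.

By Proposition 14 and Lemma 17, with conditional probability at least $1/w$, adding at most six wires joins $A_1$ to $A_2$ in $V_{i+1}$. These wires lie in the zone, at distance more than $M$ from its boundary. There are at most $Cw^{6m}$ possible sets of wires.

For each fixed location and set of wires, remove the wires one at a time by Proposition 12, with $\mathcal F=U_{i-1}\cap H(u)$. The total cost is $e^{6C_0\ell}\le w$. Therefore
$$\frac{\nu\,\mathbb P(U)}{16\,n^{1/8}w}\le Cw^{6m+1}\sum_u\mathbb P\big(U_{i-1}\cap H(u)\cap\{A_1\leftrightarrow A_2\text{ in }V_{i+1}\}\big)+O(w^{-\infty}).$$
The sum is at most $\nu\,\mathbb P(U_{i-1}\setminus U_{i+1})$. Since $Cw^{6m+2}\log^2n\le n^{1/8}$, summing over the events $U$ gives (6.1). ∎

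## 7. Proofs of Theorems 2 and 3

### 7.1. Proof of Theorem 3

With probability $1-O(R^{-\infty})$, the field $f$ satisfies $\mathcal L_{R'}$ for every integer $R'\ge R$. The paths provided at scales $R'$ and $R'+1$ are then joined, by uniqueness at scale $R'$. They all lie in one unbounded component, and this component contains every path from $\square_R$ to $\partial\square_{100mR}$. Both assertions follow. ∎

We also need a statement about topology. Let $\mathcal B_L$ be the event that the field saturates $\square_1$, that its core $\mathcal K$ is joined to $\partial\square_L$, and that
$$b_i(\mathcal K)>b_i(\mathcal K\cap\partial\square_1)\qquad\text{for all }0<i<m-\kappa .$$

**Lemma 20.** *With positive probability, $f$ satisfies $\mathcal B_L$ for all integers $L\ge2$.*

*Proof.* By Theorem 3 and stationarity, the unbounded component meets $\square_1$ with positive probability. By Lemma 6 and Borel–Cantelli, almost surely $\tau_f(x)\ge\eta e^{-|x|}$ for some random $\eta>0$.

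On these events, take a saturation $\Phi$ from Lemma 9, with $B$ larger than every $b_i(Z(f)\cap\partial\square_1)$. By Lemma 11(i), approximate $\Phi-f$ by $q*v$, with $v$ in a fixed countable set. Apply Lemma 7 to $\Phi$ on $\square_1$, and to $f$ on each $\square_L\setminus\operatorname{int}\square_1$. It follows that $f+q*v$ satisfies every $\mathcal B_L$.

Some fixed $v$ therefore works with positive probability. By the Cameron–Martin theorem, the laws of $f+q*v$ and $f$ are equivalent. ∎

### 7.2. Proof of Theorem 2

Dilate the sphere by $\sqrt d$. Set $R=\lceil\log d\rceil$ and $L=\lceil2\log^2d\rceil$.

*Step 1: local comparison.* In a gnomonic chart, use the coupling of [St, Chapter 4]:
$$\psi_d(u)=\Big(1+\frac{u\cdot u}d\Big)^{-d/2}\sum_\beta a_{d,|\beta|}\frac{\gamma_\beta u^\beta}{\sqrt{\beta!}},\qquad f(u)=e^{-u\cdot u/2}\sum_\beta\frac{\gamma_\beta u^\beta}{\sqrt{\beta!}} .$$
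Here the $\gamma_\beta$ are independent standard Gaussian vectors. The coefficients are given by $a_{d,j}^2=d(d-1)\cdots(d-j+1)/d^j$, so $|1-a_{d,j}|\le j^2/d$.

For complex $u$ with bounded imaginary part and $|u|\le\log^3d$, this gives
$$\mathbb E|\psi_d(u)-f(u)|^2\le C(1+|u|)^8/d^2.$$
Cauchy's estimates give the same bound for derivatives. By Lemmas 6 and 7, in each chart $\psi_d$ satisfies $\mathcal L_R$ with probability $1-o(1)$, and $\mathcal B_L$ with probability at least $c$.

*Step 2: independence.* Let $\xi$ now be a complex white noise on $S^{2m+1}\subset\mathbb C^{m+1}$, with values in $\mathbb C^k$. For unit vectors $x$, a covariance computation gives the representation
$$\psi_d(x)=c_d\operatorname{Re}\int_{S^{2m+1}}(x\cdot\zeta)^d\,d\xi(\zeta),\qquad c_d\le Cd^{m/2}.$$
Multiply the integrand by $\chi\big(d(1-|x\cdot\zeta|^2)/R^2\big)$. The resulting field $\tilde\psi_d$ has independent restrictions to sets whose images in $\mathbb RP^m$ are at rescaled distance more than $CR$.

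With probability $1-O(d^{-\infty})$, the $C^{r+1}$-distance between $\psi_d$ and $\tilde\psi_d$ is at most $e^{-cR^2}$. With the same probability, the margin of $\psi_d$ on $\square_L$ exceeds $e^{-R^{3/2}}$ in each of polynomially many prescribed charts. By Lemma 7, the events $\mathcal L_R$ and $\mathcal B_L$ then coincide for the two fields in all these charts.

*Step 3: the giant component.* Choose a maximal $R$-separated set on the sphere, with a chart at each of its points. Call the closed ball of radius $R$ around such a point *bad* if $\mathcal L_R$ fails in its chart.

For $\tilde\psi_d$, these events have probability $o(1)$ and a dependency graph of bounded degree. By a Peierls count, with probability $1-O(d^{-\infty})$ no connected union of bad balls contains more than $R/30$ balls. Thus each component of the bad set has diameter at most $\frac1{10}\log^2d$.

Each ball that is not bad determines a component of $Z(\psi_d)$, namely the one containing the path in $\mathcal L_R$. If two such balls intersect, they determine the same component, because the path of each crosses the uniqueness annulus of the other.

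Fill each component of the bad set by adding its small complementary regions. The filled sets are closed, pairwise nested or disjoint, and of diameter at most $\frac15\log^2d$. Let $\Omega$ be the complement of their union. If a closed subset of $S^m$ separates two points, then one of its components does (the Phragmén–Brouwer property). Hence $\Omega$ is connected, and all balls meeting $\Omega$ determine the same component $\mathcal G_d$.

Every connected set of diameter more than $\frac15\log^2d$ meets $\Omega$. Applied to balls, this proves assertion 1. A component of $Z(\psi_d)$ of diameter more than $\log^2d$ also meets $\Omega$, so it crosses the uniqueness annulus of a ball meeting $\Omega$. It therefore equals $\mathcal G_d$, which proves assertion 2.

*Step 4: Betti numbers.* Choose $cd^{m/2}$ charts whose cubes $\square_1$ are disjoint. For $\tilde\psi_d$, their events $\mathcal B_L$ split into $(\log d)^C$ families of independent events. By Hoeffding's inequality, a fixed positive fraction of them occur with probability $1-O(d^{-\infty})$.

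By assertion 2, the corresponding cores $\mathcal K_j$ lie in $\mathcal G_d$. Each is the whole intersection of $\mathcal G_d$ with its cube $\square^j$. The Mayer–Vietoris sequence gives, for $0<i<m-\kappa$,
$$b_i(\mathcal G_d)\ge\sum_j\big(b_i(\mathcal K_j)-b_i(\mathcal K_j\cap\partial\square^j)\big)\ge c\,d^{m/2}.\qquad∎$$

## Appendix. Examples of essential classes

*Proof of Corollary 4.* In each case, $W$ is the preimage, under a linear projection of $J$, of the set of $a\times b$ matrices of rank at most $\rho<\min(a,b)$. Zero sets correspond to $(a,b,\rho)=(k,1,0)$, and differentials to $(a,b)=(k,m)$.

The matrices of rank exactly $\rho$ form a connected manifold of codimension $\kappa=(a-\rho)(b-\rho)$, which is dense in this set. The matrices of smaller rank, if there are any, have codimension $(a-\rho+1)(b-\rho+1)\ge\kappa+3$. This proves (a).

For (b), let $\Gamma=\{\pm1\}^a$ change the signs of the rows. In each case it acts through $O(k)$. Let it act antipodally on the factors of
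$$\tilde N=(S^0)^\rho\times(S^{b-\rho})^{a-\rho}.$$
Send $(u_1,\dots,u_a)$ to the matrix whose $i$-th row is $u_ie_i$ for $i\le\rho$, and $(0,\bar u_i)\in\mathbb R^\rho\times\mathbb R^{b-\rho}$ for $i>\rho$. Here $\bar u_i$ is $u_i$ without its last coordinate. Set the remaining coordinates of the jet to zero.

The rank is at most $\rho$ exactly when all the $\bar u_i$ vanish. This is a transverse intersection along a single orbit. ∎
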